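# Commensurability of uniform lattices: Davis complexes and a hyperbolic counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary Coxeter group $W$, we show that a uniform lattice of the Davis complex is commensurable with $W$ as soon as its convex subgroups are separable. Hence the Davis complex of any Gromov-hyperbolic Coxeter group has a single commensurability class of uniform lattices. We also show that no such theorem holds for general cube complexes. We construct a Gromov-hyperbolic CAT(0) square complex with infinitely many special uniform lattices, no two of which are abstractly commensurable. This settles two problems of Haglund.

## 1 Introduction

This paper is about the following question.

*Do two compact nonpositively curved complexes with the same universal cover $X$ have a common finite cover?*

A *uniform lattice* of a locally finite complex $X$ is a subgroup of $\mathrm{Aut}(X)$ acting properly and cocompactly. Two uniform lattices are *commensurable* if they have finite index subgroups that are conjugate in $\mathrm{Aut}(X)$. They are *abstractly commensurable* if they have isomorphic finite index subgroups. The question asks whether the two deck groups are commensurable.

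The answer is yes for trees, by Leighton [15] and Bass and Kulkarni [2]. It is no for products of trees, by Wise [22] and Burger and Mozes [5]. Haglund [10] found that separability decides the matter in many cases. (A subgroup is *separable* if it is an intersection of finite index subgroups.) He proved that all uniform lattices of Bourdon's building $I_{p,q}$ are commensurable when $p\ge6$. More generally, he treated lattices with separable quasiconvex subgroups in two settings: type-preserving lattices of hyperbolic right-angled buildings, and lattices of certain two-dimensional Davis complexes. In these hyperbolic settings the separability hypothesis always holds, by Agol's later theorem [1]. After work of Huang [13] and Woodhouse [24], Shepherd [20] extended Haglund's criterion to all uniform lattices of the right-angled building of any graph product of finite groups. This covers the Davis complexes of right-angled Coxeter groups.

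### 1.1 Davis complexes

Our first result removes every restriction on the Coxeter group. Convex subgroups are defined in Section 3. Each of them acts cocompactly on a convex subset.

**Theorem 1.1.** *Let $(W,S)$ be any Coxeter system with $S$ finite, and let $X$ be its Davis complex. A uniform lattice of $X$ whose convex subgroups are separable is commensurable with $W$.*

**Corollary 1.2.** *If $W$ is Gromov-hyperbolic, then all uniform lattices of $X$ are commensurable.*

The earlier results require $W$ to be either two-dimensional [10, Theorem 1.7 and Section 14] or right-angled [20]. Theorem 1.1 contains Theorem 1.7 of [10], and the sufficiency half of Shepherd's criterion for Coxeter groups. Since $I_{p,q}$ is a Davis complex for even $p$, it also contains that case of [10, Theorem 1.1]. Products of trees show that the separability hypothesis cannot be omitted.

### 1.2 Square complexes

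These results suggest a general theorem. Haglund asked whether two special uniform lattices of a locally compact CAT(0) cube complex are always commensurable [10, Problem 2.4]. Here "special" is in the sense of Haglund and Wise [11]. He also asked for a hyperbolic CAT(0) square complex with two noncommensurable uniform lattices [10, Problem 2.3]; see also Farb, Hruska and Thomas [8]. The examples in products of trees are not hyperbolic, and neither are those of Forester [9] and of Dergacheva and Klyachko [7].

We show that the general theorem is false, even in dimension two and even for abstract commensurability.

**Theorem 1.3.** *There is a locally finite, one-ended, Gromov-hyperbolic CAT(0) square complex without free faces that has infinitely many torsion-free special uniform lattices, no two of which are abstractly commensurable.*

**Corollary 1.4.** *There are infinitely many compact nonpositively curved special square complexes with the same hyperbolic universal cover, no two of which have homotopy equivalent finite covers.*

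Here is why separability of quasiconvex subgroups does not help. In a Davis complex the obstructions to commensurability are carried by convex subcomplexes. In our example the obstruction is carried by a finitely generated subgroup that is not quasiconvex, and it survives in every finite cover.

## 2 Outline of paper

The paper has two independent parts.

Part I proves Theorem 1.1. Section 3 describes automorphisms of a Davis complex by their local actions. In Section 4 we restate the problem as the search for an invariant section of a *gauge*. Gauges are an abstraction of Haglund's systems of local reflections and of Shepherd's groupoids, flexible enough to be restricted to residues. Section 5 shows that certain cohomology classes die in finite index subgroups. In Section 6 we find the section by a double induction, on the rank of $W$ and on the order of the structure group. Induction along convex subcomplexes, with separability used at each step, is also the strategy of [24] and [20].

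Part II proves Theorem 1.3. Section 7 sets up a version of the Rips construction [17], due essentially to Wise [23]. In Section 8 we glue copies of the resulting complex to get compact complexes $Z_n$ with a common universal cover. In Section 9 we distinguish their fundamental groups by a colouring invariant.

We do not prove the converse of Theorem 1.1 for nonhyperbolic $W$, and we leave the following questions open.

**Problem 2.1.** Are any two uniform lattices of a Fuchsian building commensurable?

**Problem 2.2.** Is there a complex as in Theorem 1.3 whose lattices do not split over cyclic subgroups?

# Part I. Commensurability in Davis complexes

## 3 Residues, walls and sheets

We use the following standard facts; see Davis [6]. The Davis complex $X$ has vertex set $W$, and one cell for each coset $wW_T$ with $T\subset S$ and $W_T$ finite. The edge $\{w,ws\}$ has *type* $s$. With Moussong's metric, $X$ is CAT(0) and $\mathrm{Aut}(X)$ acts by isometries.

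A *residue* is a coset $wW_J$ with $J\subset S$, or the subcomplex it spans. This subcomplex is convex and is a copy of the Davis complex of $W_J$.

A *wall* is the fixed set of a reflection. It bounds two convex closed *half-spaces*. The combinatorial distance between two vertices is the number of walls separating them. The edges crossing a wall form a class of the equivalence relation generated by being opposite in a 2-cell. So $\mathrm{Aut}(X)$ permutes the walls.

For $s\in S$ put $s^*=\{t\in S: m_{st}<\infty\}$, so that $s\in s^*$. Let $\mathrm{Aut}(W,S)$ be the group of permutations of $S$ preserving the Coxeter matrix. The *local action* $\sigma(g,w)\in\mathrm{Aut}(W,S)$ of $g\in\mathrm{Aut}(X)$ at $w$ is defined by
$$g(ws)=g(w)\,\sigma(g,w)(s).$$
It satisfies $\sigma(gh,w)=\sigma(g,hw)\sigma(h,w)$. Moreover $g\in W$ if and only if $\sigma(g,w)=1$ for all $w$.

**Lemma 3.1.** *A map $\varphi\colon W\to\mathrm{Aut}(W,S)$ is of the form $\sigma(g,\cdot)$ if and only if $\varphi(w)$ and $\varphi(ws)$ agree on $s^*$ for all $w$ and $s$.*

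*Proof.* The condition is necessary because types alternate around each 2-cell. Conversely, define $g$ along edge paths by $g(1)=1$ and $g(ws)=g(w)\varphi(w)(s)$. On a cell $wW_T$ the restriction of $\varphi(\cdot)$ to $T$ is constant. Hence $g$ is well defined and maps cells isomorphically to cells. It induces isomorphisms of vertex links, so it is a covering of $X$, and therefore an automorphism. ∎

**Definition 3.2.** A *sheet* of type $s$ is the set $M$ of all edges of type $s$ in a residue $wW_{s^*}$. This residue is the *carrier* $N(M)$. The sheet is *central* if $N(M)=W$. Two distinct sheets *cross* if some 2-cell has an edge in each.

The sheets partition the edges. By Lemma 3.1, $\sigma(g,w)(s)$ is constant on $wW_{s^*}$, so $\mathrm{Aut}(X)$ permutes the sheets. Each edge of $N(M)$ lies in $M$ or in a sheet crossing $M$. The carriers of crossing sheets meet.

**Definition 3.3.** Let $\Lambda$ act properly and cocompactly on $X$ by automorphisms, possibly with finite kernel. A subgroup is *convex* if it preserves, and is cocompact on, a nonempty intersection of residues and closed half-spaces. We say that $\Lambda$ has *property* (S) if its convex subgroups are separable.

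Finite index subgroups of convex subgroups are convex. We will often use the following fact. Suppose $H$ is cocompact on a closed set $P$ and preserves a locally finite family of closed sets $Y$. Then finitely many orbits of sets $Y$ meet $P$, and each stabilizer $H_Y$ is cocompact on $P\cap Y$. In particular, stabilizers of walls and of sheets are convex.

Property (S) passes to finite index subgroups. It also passes to $\Lambda_M$ acting on $N(M)$, because the half-spaces of $N(M)$ are traces of half-spaces of $X$.

The next lemma is standard; compare [10, Lemma 10.2 and Remark 10.3].

**Lemma 3.4.** *Assume that $\Lambda$ has property* (S).

1. *If $H$ is convex and $L\le H$ has finite index, then $\Lambda'\cap H\le L$ for some finite index normal subgroup $\Lambda'\le\Lambda$.*
2. *There is a finite index subgroup $\Lambda_0$ such that distinct walls in one $\Lambda_0$-orbit are disjoint, and sheets in one $\Lambda_0$-orbit do not cross.*

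*Proof.* (1) Separate $L$ from representatives of its nontrivial cosets in $H$, and take the normal core.

(2) Let $M$ be a wall or a sheet. The elements moving $M$ to a different wall that meets it, or to a sheet that crosses it, form finitely many nontrivial double cosets of $\Lambda_M$. Some finite index subgroup containing $\Lambda_M$ avoids them. Intersect the normal cores of these subgroups, taking one $M$ in each $\Lambda$-orbit. ∎

## 4 Gauges and their sections

**Definition 4.1.** A *gauge* on $X$ consists of a finite group $A$ and a subgroup $F(M)\le A$ for each sheet $M$. We require that $F(M)$ and $F(M')$ normalize each other whenever $M$ and $M'$ cross.

A *section* over $Y\subset W$ is a map $\varphi\colon Y\to A$ such that $\varphi(w)^{-1}\varphi(w')\in F(M)$ for every edge $\{w,w'\}\in M$ with both ends in $Y$. It is *global* if $Y=W$.

A *cocycle* is a map $c\colon\Lambda\times W\to A$ such that each $c(\lambda,\cdot)$ is a global section and
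$$c(\lambda\mu,w)=c(\lambda,\mu w)\,c(\mu,w),\qquad c(\lambda,w)F(M)c(\lambda,w)^{-1}=F(\lambda M)\quad\text{for } w\in N(M).$$

Given a cocycle, $\lambda\in\Lambda$ sends a section $\varphi$ over $Y$ to the section $\lambda*\varphi$ over $\lambda Y$ defined by $(\lambda*\varphi)(\lambda w)=\varphi(w)c(\lambda,w)^{-1}$. This is an action. So $\varphi$ is invariant under $\lambda$ when $\varphi(\lambda w)c(\lambda,w)=\varphi(w)$ for all $w$.

Theorem 1.1 will follow from the next statement, proved in Section 6.

**Theorem 4.2.** *Assume that $\Lambda$ has property* (S). *For every gauge and every cocycle, some global section is invariant under a finite index subgroup of $\Lambda$.*

### 4.1 Change of gauge

For a global section $\varphi$, put
$$F^\varphi(M)=\varphi(w)F(M)\varphi(w)^{-1}\quad(w\in N(M)),\qquad c^\varphi(\lambda,w)=\varphi(\lambda w)\,c(\lambda,w)\,\varphi(w)^{-1}.$$
The group $F^\varphi(M)$ does not depend on $w$. Indeed, along an edge of $N(M)$ the section is multiplied on the right by an element normalizing $F(M)$.

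Direct substitution shows that $(A,F^\varphi)$ is a gauge with cocycle $c^\varphi$, and that $\psi\mapsto\psi\varphi^{-1}$ is an equivariant bijection from the old sections to the new ones. Here and below, products and inverses of $A$-valued maps are taken pointwise.

### 4.2 Extension of sections

Let $D(w)=\{s:\ell(ws)<\ell(w)\}$. Recall that $W_{D(w)}$ is finite, and that $w$ is the longest element of $wW_{D(w)}$. It is also the unique shortest element of $wW_{S\setminus D(w)}$. For $a\in A$, let $\delta_{w,a}\colon W\to A$ be equal to $a$ on $wW_{S\setminus D(w)}$ and to $1$ elsewhere. List $W$ as $w_1,w_2,\dots$ in order of nondecreasing length.

The following expansion is a nonabelian analogue of Solomon's decomposition by descent sets [21].

**Lemma 4.3.** *Let $(F_s)_{s\in S}$ be normal subgroups of $A$. Put $F_T=\bigcap_{s\in T}F_s$ and $F_\emptyset=A$. Consider the gauge assigning $F_s$ to every sheet of type $s$. Its global sections form a group, and they are exactly the products*
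$$\delta_{w_1,a_1}\,\delta_{w_2,a_2}\cdots\qquad\text{with } a_i\in F_{D(w_i)}.$$
*The $a_i$ are unique. Every section over an initial segment of the list extends to a global section.*

*Proof.* Sections over a given set form a group because the $F_s$ are normal. An edge leaving $wW_{S\setminus D(w)}$ has its type in $D(w)$. So $\delta_{w,a}$ is a section when $a\in F_{D(w)}$. Since $\delta_{w_i,a}(w_j)=1$ for $j<i$, the product is finite at each vertex and determines the $a_i$.

Let $\varphi$ be a section over an initial segment containing $w_i$. Suppose that $\psi=(\delta_{w_1,a_1}\cdots\delta_{w_{i-1},a_{i-1}})^{-1}\varphi$ is trivial at $w_1,\dots,w_{i-1}$. Then $\psi(w_is)=1$ for each $s\in D(w_i)$, so $a_i=\psi(w_i)$ lies in $F_{D(w_i)}$. By induction $\varphi$ agrees on its domain with a product of the required form. ∎

**Lemma 4.4.** *In any gauge, a section over a residue extends to a global section.*

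*Proof.* After translating, the residue is $W_J$. We define $\varphi(w)$ for $w\notin W_J$ in order of increasing length. Put $T=D(w)$. When we reach $w$, its neighbours already treated are the $ws$ with $s\in T$, and $\varphi$ is defined on $wW_T\setminus\{w\}$.

For $s\in T$, all edges of type $s$ in the cell $wW_T$ lie in one sheet $M_s$, and these sheets cross pairwise. So the groups $F(M_s)$ are normal in the group $A_0$ that they generate. The set $wW_T\setminus\{w\}$ is connected, so $\varphi$ maps it into a single left coset of $A_0$. Multiply by a constant and apply Lemma 4.3 to the finite Coxeter group $W_T$. This gives a suitable value at $w$. ∎

### 4.3 Removing a family of sheets

**Lemma 4.5.** *Let $\mathcal O$ be a $\Lambda$-invariant family of sheets, no two of which cross. Suppose that for each $M\in\mathcal O$ we have a section $\psi_M$ over $N(M)$, with $\lambda*\psi_M=\psi_{\lambda M}$. Then there is a global section $\varphi$ such that $c^\varphi$ remains a cocycle when $F^\varphi(M)$ is replaced by $\{1\}$ for all $M\in\mathcal O$.*

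*Proof.* We claim that there is a global section $\varphi$ such that, for each $M\in\mathcal O$, the map $\varphi\psi_M^{-1}$ takes equal values at the two ends of every edge of $M$. The claim does not involve $\Lambda$. By compactness of $A^W$ it suffices to treat finitely many sheets $M_1,\dots,M_r$. We use induction on $r$, for all gauges at once.

Extend $\psi_{M_1}$ to a global section $\varphi_1$ by Lemma 4.4. Pass to the gauge $F^{\varphi_1}$ and replace the group of $M_1$ by $\{1\}$. The result is still a gauge. For $j\ge2$ the carrier $N(M_j)$ contains no edge of $M_1$, so $\psi_{M_j}\varphi_1^{-1}$ is a section of this gauge. By induction there is a global section $\varphi'$ adapted to these $r-1$ sections. It is constant on each edge of $M_1$. Then $\varphi=\varphi'\varphi_1$ proves the claim.

For $w\in N(M)$ we have $c(\lambda,w)=\psi_{\lambda M}(\lambda w)^{-1}\psi_M(w)$. Therefore
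$$c^\varphi(\lambda,w)=(\varphi\psi_{\lambda M}^{-1})(\lambda w)\cdot\big((\varphi\psi_M^{-1})(w)\big)^{-1}.$$
This is constant on each edge of $M$, as required. ∎

## 5 Killing cohomology classes

In this section $\Lambda$ has property (S), and $V$ is a finite abelian group with trivial action. Call an $H$-module $E$ *virtually acyclic* if $\varinjlim H^i(H';E)=0$ for all $i\ge1$, where $H'$ runs over the finite index subgroups of $H$. These direct limits fit into the usual long exact sequences.

The argument below is of a kind familiar from Serre's notion of a good group [19]. Haglund proves a statement of this type in degree 2 for polygonal complexes [10, Section 10].

**Lemma 5.1.** *Let $H\le\Lambda$ act on a set $\Omega$ with finitely many orbits and convex stabilizers. If $V$ is virtually acyclic over every $H_\omega$, then $V^\Omega$ is virtually acyclic over $H$.*

*Proof.* Let $\alpha\in H^i(H';V^\Omega)$ with $i\ge1$. For $L\le H'$, let $\alpha_{L,\omega}\in H^i(L_\omega;V)$ be obtained by restricting to $L_\omega$ and evaluating at $\omega$. By Shapiro's lemma [4, III.6.2], $\alpha$ vanishes on $L$ if and only if every $\alpha_{L,\omega}$ vanishes.

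By the hypothesis and Lemma 3.4(1), there is a finite index normal subgroup $L\le H'$ with $\alpha_{L,\omega}=0$ for one $\omega$ in each $H'$-orbit. Conjugating by $H'$ gives the same for all $\omega$. ∎

**Lemma 5.2.** *The module $V$ is virtually acyclic over every convex subgroup $H$.*

*Proof.* We may assume $H\le\Lambda_0$, with $\Lambda_0$ as in Lemma 3.4(2). Each $\Lambda_0$-orbit of walls defines a bipartite tree, whose vertices are these walls and the closures of their complementary regions. There are finitely many such trees. We use induction on the number of them in which $H$ fixes no vertex.

Suppose $H$ fixes a vertex in each tree. Counting separating walls shows that $H$ has bounded orbits in $X$. So $H$ is finite and there is nothing to prove.

Otherwise choose a tree in which $H$ fixes no vertex. Let $P$ be a set as in Definition 3.3 on which $H$ is cocompact. The walls and regions meeting $P$ span a subtree with finitely many $H$-orbits of vertices and edges. The stabilizer in $H$ of a vertex $Y$ is cocompact on $P\cap Y$, so it is convex. An edge stabilizer has index at most 2 in a wall stabilizer, so it is convex too. The induction hypothesis applies to all these groups.

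The subtree gives an exact sequence
$$0\to V\to V^{\mathrm{vertices}}\to V^{\mathrm{edges}}\to0 .$$
Its last two terms are virtually acyclic by Lemma 5.1. This proves the vanishing for $i\ge2$. For $i=1$ a class is a homomorphism to $V$, and it vanishes on its kernel. ∎

## 6 Finding an invariant section

### 6.1 The central case

**Proposition 6.1.** *Theorem 4.2 holds when $F(M)=\{1\}$ for every noncentral sheet $M$.*

*Proof.* Let $S_0=\{s:s^*=S\}$. The central sheets are the sets $M_s$ of all edges of type $s$, for $s\in S_0$. They cross pairwise. After passing to a finite index subgroup, $\Lambda$ preserves each $M_s$. It then permutes the cosets of $W_{S\setminus T}$ for each $T\subset S_0$.

Put $F_s=F(M_s)$ for $s\in S_0$, and $F_s=\{1\}$ otherwise. The common normalizer of the $F_s$ contains all of them and all values of $c$. Replacing $A$ by this normalizer, we are in the situation of Lemma 4.3. We use induction on $|A|$, the case $|A|=1$ being trivial.

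Let $A'$ be a maximal proper normal subgroup of $A$, and let $V=A/A'$. For a nonempty family $\Delta$ of subsets of $S_0$ that is closed under taking subsets, define
$$\mathcal V_\Delta=\Big\{\prod_i\delta_{w_i,v_i}\ :\ v_i\in V,\ \ v_i=1\text{ unless }D(w_i)\in\Delta\Big\}\subset V^W.$$
When $\Delta$ consists of all subsets of $T$ we write $\mathcal V_T$. By Lemma 4.3, $\mathcal V_T$ is the group of maps $W\to V$ that are constant on the cosets of $W_{S\setminus T}$.

Now take $\Delta=\{T:F_T\not\subset A'\}$. Since $V$ is simple, $F_T$ maps onto $V$ for $T\in\Delta$. By Lemma 4.3, the group of global sections maps onto $\mathcal V_\Delta$. In particular the reduction $\bar c(\lambda,\cdot)$ of $c(\lambda,\cdot)$ lies in $\mathcal V_\Delta$. We claim that there is $\bar\varphi\in\mathcal V_\Delta$ with
$$\bar\varphi(\lambda w)\,\bar c(\lambda,w)=\bar\varphi(w)\tag{1}$$
for all $w$ and all $\lambda$ in some finite index subgroup.

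*Suppose $V$ is abelian.* By uniqueness of expansions, for any two families as above we have
$$\mathcal V_{\Delta'}+\mathcal V_{\Delta''}=\mathcal V_{\Delta'\cup\Delta''},\qquad \mathcal V_{\Delta'}\cap\mathcal V_{\Delta''}=\mathcal V_{\Delta'\cap\Delta''}.$$
So all these groups are sums of groups $\mathcal V_T$, and hence are right $\Lambda$-modules under precomposition.

Each $\mathcal V_T$ is virtually acyclic, by Lemmas 5.1 and 5.2 applied to the set of cosets of $W_{S\setminus T}$. A family with several maximal elements is a union of two smaller families $\Delta'$ and $\Delta''$, and there is an exact sequence
$$0\to\mathcal V_{\Delta'\cap\Delta''}\to\mathcal V_{\Delta'}\oplus\mathcal V_{\Delta''}\to\mathcal V_{\Delta'\cup\Delta''}\to0 .$$
By induction on the size of the family, $\mathcal V_\Delta$ is virtually acyclic. Thus the 1-cocycle $\lambda\mapsto\bar c(\lambda,\cdot)$ is a coboundary on a finite index subgroup. This is (1).

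*Suppose $V$ is nonabelian.* We have $[F_T,F_{T'}]\subset F_{T\cup T'}$ and $[V,V]=V$, so $\Delta$ is closed under unions. Thus $\mathcal V_\Delta=\mathcal V_T$ for some $T$, and $\bar c(\lambda,\cdot)$ is a function on the set of cosets $Y$ of $W_{S\setminus T}$.

The map $\lambda\mapsto\bar c(\lambda,Y)$ is a homomorphism on the convex subgroup $\Lambda_Y$. By the cocycle identity, the kernels for $Y$ and $\mu Y$ are conjugate by $\mu$. Lemma 3.4(1) therefore gives a finite index normal subgroup $\Lambda'$ such that every $\Lambda'_Y$ lies in the corresponding kernel. Choose one coset $Y$ in each $\Lambda'$-orbit, and put $\bar\varphi(\lambda Y)=\bar c(\lambda,Y)^{-1}$ for $\lambda\in\Lambda'$. This is well defined and satisfies (1).

In either case, lift $\bar\varphi$ to a global section $\varphi$. On a finite index subgroup, $c^\varphi$ takes its values in $A'$. It is then a cocycle for the gauge given by $A'$ and the groups $F_s\cap A'$. By induction this gauge has a global section $\psi$ invariant under a further finite index subgroup. Then $\psi\varphi$ is the required section. ∎

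### 6.2 The general case

*Proof of Theorem 4.2.* We use induction on $|S|$. Take $\Lambda_0$ as in Lemma 3.4(2), and let $\mathcal O_1,\dots,\mathcal O_n$ be the $\Lambda_0$-orbits of noncentral sheets. We treat these families in turn. Suppose we have reduced to a finite index subgroup $\Lambda_j\le\Lambda_0$ and a gauge with cocycle whose groups are trivial on $\mathcal O_1,\dots,\mathcal O_j$.

Let $M\in\mathcal O_{j+1}$. Its carrier is a Davis complex of smaller rank. Each sheet of $N(M)$ lies in a sheet of $X$, and crossing sheets lie in crossing sheets. So the gauge and the cocycle restrict to $N(M)$. By induction, some section over $N(M)$ is invariant under a finite index subgroup of $(\Lambda_j)_M$.

Apply Lemma 3.4(1) to one sheet in each of the finitely many $\Lambda_j$-orbits in $\mathcal O_{j+1}$. We get a finite index normal subgroup $\Lambda_{j+1}\le\Lambda_j$ such that $(\Lambda_{j+1})_M$ fixes a section over $N(M)$ for each of these sheets. By normality the same holds for every $M\in\mathcal O_{j+1}$. Choose such a section for one sheet in each $\Lambda_{j+1}$-orbit, and translate it by $\Lambda_{j+1}$.

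Lemma 4.5 now gives a gauge with cocycle whose groups are trivial on $\mathcal O_1,\dots,\mathcal O_{j+1}$. An invariant global section of the new gauge yields one of the old gauge, by Section 4.1. After $n$ steps Proposition 6.1 applies. ∎

*Proof of Theorem 1.1.* Let $\Lambda$ be the lattice and let $A=\mathrm{Aut}(W,S)$. For a sheet $M$ of type $s$, let $F(M)$ be the pointwise stabilizer of $s^*$. If $t\in s^*$, this group fixes $t$, so it preserves $t^*$ and normalizes the pointwise stabilizer of $t^*$. Hence we have a gauge. By Lemma 3.1 its global sections are the maps $\sigma(g,\cdot)$, and $\sigma$ is a cocycle.

By Theorem 4.2 there are $g\in\mathrm{Aut}(X)$ and a finite index subgroup $\Lambda'$ such that
$$\sigma(g\lambda,w)=\sigma(g,\lambda w)\sigma(\lambda,w)=\sigma(g,w)$$
for all $\lambda\in\Lambda'$ and $w\in W$. The left side also equals $\sigma(g\lambda g^{-1},gw)\sigma(g,w)$. So $g\lambda g^{-1}$ has trivial local actions, and $g\Lambda'g^{-1}\le W$. The index is finite because $\Lambda'$ is cocompact. ∎

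*Proof of Corollary 1.2.* Niblo and Reeves [16] show that the CAT(0) cube complex dual to the walls of $X$ is locally finite, and that $W$ acts on it properly and cocompactly when $W$ is hyperbolic. The group $\mathrm{Aut}(X)$ acts on this cube complex, and the vertex set of $X$ embeds in it equivariantly with coarsely dense image. So every uniform lattice $\Lambda$ of $X$ acts on it properly and cocompactly.

By Agol's theorem [1], a hyperbolic group with such an action is virtually special and has separable quasiconvex subgroups. Convex subgroups of $\Lambda$ are quasiconvex, so Theorem 1.1 applies. ∎

# Part II. Incommensurable lattices in a hyperbolic square complex

## 7 A Rips complex

In links of square complexes we give every edge length 1. Nonpositive curvature then means that links have girth at least 4. An edge path is a local geodesic when its incoming and outgoing directions are at distance at least 2 at each vertex.

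Let $Q$ be Higman's group
$$Q=\langle x_1,\dots,x_4\mid x_ix_{i+1}x_i^{-1}x_{i+1}^{-2},\ i\in\mathbb Z/4\rangle .$$
It has no proper subgroup of finite index, and $x=x_1$ has infinite order in it ([12], [18, I.1.4]). In particular $Q$ is not cyclic.

Take $k=150$ further letters $a_1,\dots,a_k$. Let $r$ range over the four relators of $Q$ and the $8k$ words $x_i^{\pm1}a_jx_i^{\mp1}$. For each $r$, choose a positive word $U_r$ of length 18 in the $a_j$. We require that no subword $a_ja_j$ occurs, and that no two-letter subword occurs twice in the whole family. Such words can be cut from an Eulerian circuit of the complete directed graph on $k$ vertices, since $k(k-1)\ge18(8k+4)$. Put
$$\Gamma=\langle x_i,a_j\mid rU_r\rangle,\qquad K=\langle a_1,\dots,a_k\rangle\le\Gamma .$$
Then $K$ is normal and $\Gamma/K\cong Q$. Every finite index subgroup of $\Gamma$ maps onto $Q$.

Consider the presentation complex, with vertex $o$. Let $r$ have length $p\le5$. In the polygon of $rU_r$, draw disjoint diagonals from the $p+1$ vertices of the subpath $r$ to the vertices in positions $4,6,\dots,4+2p$ along $U_r$. This cuts the polygon into regions with at least five sides each. Cut each region into squares by joining its centre to the midpoints of its sides.

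Call the resulting square complex $B$. Each generator is a loop of length 2 in $B$. Let $b$ be the loop $a_1$, which is an embedded circle.

**Lemma 7.1.** *The complex $B$ is nonpositively curved and has no free faces. In the link of $o$, the two ends of $b$ are at distance at least 3. Every square has a corner at a vertex whose link is a cycle of length at least 5.*

*Proof.* The link of a centre is a cycle of length at least 5. The link of a midpoint is a complete bipartite graph $K_{2,n}$ with $n\ge2$.

Let $L$ be the link of $o$ in the presentation complex. It has no loops, because the relators are cyclically reduced. The ends of the $a_j$ span a simple bipartite subgraph of $L$, with the initial ends on one side and the terminal ends on the other. The two ends of $a_1$ are not adjacent.

The link of $o$ in $B$ is a subdivision of $L$. Every edge of $L$ incident to an end of some $x_i$ is subdivided by a diagonal. So a cycle through an end of $x_i$ has length at least 4, and so does a path between the ends of $b$ through such a vertex. All other cycles and paths lie in the bipartite subgraph, which gives the stated bounds. Finally, every edge of $B$ lies in at least two sides of squares. ∎

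Thus $\Gamma$ is torsion-free. The lifts of $b$ to $\widetilde B$ are disjoint geodesic lines, which we call *seams*. The stabilizer of a seam is a conjugate of $\langle a_1\rangle$.

**Lemma 7.2.**

1. *No nontrivial element of $\Gamma$ stabilizes two distinct seams.*
2. *A lift of a generator other than $a_1$ has its endpoints on distinct seams.*
3. *If a finite index subgroup $\Gamma'\le\Gamma$ acts on a tree without inversions and with cyclic (possibly trivial) edge stabilizers, then it fixes a vertex.*

*Proof.* (1) Otherwise the two seams bound a flat strip [3, II.2.13]. This gives a path of length 2 between the ends of $b$ in the link of $o$, contradicting Lemma 7.1.

(2) The lift is a geodesic segment not contained in a seam, and seams are convex.

(3) This is a known feature of Rips groups; compare [14]. Suppose $\Gamma'$ fixes no vertex. The subgroup $K'=K\cap\Gamma'$ is finitely generated and normal in $\Gamma'$, and $\Gamma'/K'\cong Q$.

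If $K'$ fixes a vertex, then its fixed subtree is $\Gamma'$-invariant and so contains an edge. Hence $K'$ is cyclic. It contains a nontrivial power of $a_1$, which therefore generates a normal subgroup of $\Gamma'$. By (1), $\Gamma'$ stabilizes a seam, so it is cyclic. This is impossible because $\Gamma'$ maps onto $Q$.

So $K'$ has a unique minimal invariant subtree, with finitely many $K'$-orbits of edges. This subtree is $\Gamma'$-invariant. For an edge $e$ in it, $K'\Gamma'_e$ has finite index in $\Gamma'$. Then the cyclic group $\Gamma'_e$ maps onto $Q$, which is again impossible. ∎

## 8 Complexes with a common universal cover

### 8.1 Two systems of curves

Glue three copies $B_0,B_1,B_2$ of $B$ along $b$, and call the result $R$. It is nonpositively curved by Lemma 7.1. Put $\Sigma=\{a_2,\dots,a_k,x\}$, regarded as a set of loops in $B_0$. For $i=1,2$, let $t_i$ be the copy of the loop $x$ in $B_i$.

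**Definition 8.1.** The *straight system* consists of the closed paths
$$c_{s,i}=t_i\,s\,t_i\,s^{-1}\qquad(s\in\Sigma,\ i=1,2).$$
The *twisted system* is the same, except that the two curves with $s=x$ are replaced by
$$c_{x,1}=t_1\,x\,t_2\,x^{-1},\qquad c_{x,2}=t_2\,x\,t_1\,x^{-1}.$$
In both systems we call $s$ the *label* of $c_{s,i}$.

Each curve has length 8. At every passage through $o$ it changes from one copy of $B$ to another, along edges not in $b$. So it is a local geodesic.

Fix one of the two systems. The letter $s$ occurs in $c_{s,i}$ exactly once with positive exponent, and this occurrence is preceded by $t_i$. The letters $t_i$ occur only with positive exponent. Hence no curve is a proper power, and no curve is a cyclic permutation of another curve or of the inverse of any curve.

Regard the curves as periodic maps $\mathbb R\to R$. Their lifts to $\widetilde R$ are labelled parametrized geodesics, called *marked lines*. By the previous paragraph, the image of a marked line determines its label, and determines its parametrization up to a shift by a multiple of 8.

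**Lemma 8.2.**

1. *Some automorphism of $\widetilde R$ carries the marked lines of the twisted system onto those of the straight system, respecting labels and parametrizations.*
2. *The automorphisms of $\widetilde R$ preserving the straight system in this sense act transitively on the marked lines with a given label.*

*Proof.* (1) Since $a_1\in K$, there is a homomorphism $\pi_1R\to Q$ that is the quotient map on $\pi_1B_0$ and is trivial on $\pi_1B_1$ and $\pi_1B_2$. Let $\widehat R$ be the corresponding regular cover. It consists of a cover $\widehat B$ of $B_0$, with vertices $o_q$ $(q\in Q)$ above $o$, together with copies $B_{q,1}$ and $B_{q,2}$ of $B$. These two copies are attached along the closed lift of $b$ at $o_q$. The lift of $a_j$ at $o_q$ is closed, and the lift of $x$ at $o_q$ ends at $o_{qx}$.

Since $x$ has infinite order, there is a map $\eta\colon Q\to\{0,1\}$ with $\eta(qx)\ne\eta(q)$ for all $q$. Let $\theta$ be the automorphism of $\widehat R$ that fixes $\widehat B$ and exchanges $B_{q,1}$ with $B_{q,2}$ exactly when $\eta(q)=1$.

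Then $\theta$ permutes the lifts of the curves with label $a_j$. A lift of a twisted curve with label $x$ visits $B_{q,i}$ and $B_{qx,3-i}$. Exactly one of these is moved by $\theta$, so the image is a lift of a straight curve. Every lift of a straight curve with label $x$ arises in this way. Now lift $\theta$ to $\widetilde R$.

(2) The deck group is transitive on the lifts of each curve. The automorphism of $R$ exchanging $B_1$ and $B_2$ exchanges $c_{s,1}$ and $c_{s,2}$. ∎

### 8.2 The complexes $Z_n$

**Definition 8.3.** For $n\ge1$, take copies $R^m$ of $R$ indexed by $m\in\mathbb Z/n$. Equip $R^0$ with the twisted system and every other copy with the straight system. For each $m$ and each $s\in\Sigma$, attach an annulus made of a row of eight squares. Its two boundary circles are glued to $c_{s,1}$ in $R^m$ and to $c_{s,2}$ in $R^{m+1}$, matching the parametrizations. Call the result $Z_n$, and put $H_n=\pi_1Z_n$.

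The universal cover $\widetilde Z_n$ is a tree of spaces. Its vertex spaces are copies of $\widetilde R$, called *blocks*. They are joined by strips of width 1, and each marked line bounds exactly one strip.

**Proposition 8.4.** *The complexes $Z_n$ are nonpositively curved and have no free faces. Their universal covers are Gromov-hyperbolic, one-ended, and all isomorphic.*

*Proof.* Each passage of a curve through a vertex adds to the link a path of length 2. Its endpoints were previously at distance at least 2. So the girth stays at least 4. No free face is created.

By the flat plane theorem [3, III.H.1.5], hyperbolicity will follow if $\widetilde Z_n$ contains no flat plane. Such a plane is a union of squares, and it determines a cycle of length 4 in the link of each of its vertices. The annuli do not meet the centres of the regions of $B$. So by Lemma 7.1 the plane contains no square of a block. If it contains one square of a strip, it contains the whole strip. Thus the plane is a union of parallel strips, and two of them share a boundary line. This is impossible.

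The group $\Gamma$ is one-ended, by Lemma 7.2(3) and Stallings' theorem. The group $H_n$ is obtained from copies of $\Gamma$ by amalgams and HNN extensions over infinite subgroups, so it is one-ended too.

Finally we build an isomorphism $\widetilde Z_n\to\widetilde Z_{n'}$ one block at a time. By Lemma 8.2, given any two blocks and a marked line with the same label in each, some isomorphism of the blocks respects all marked lines and matches the two given ones. Start with such an isomorphism on one block. Extend it across each adjacent strip, then over the block on the other side of that strip, and continue outwards along the tree. ∎

## 9 Distinguishing the lattices

### 9.1 Colourings

Each block $P$ is itself a tree of spaces. It is made of copies of $\widetilde B$, called *pieces*, glued along seams. Let $T_P$ be the bipartite incidence tree of pieces and seams. Every seam lies in three pieces, one above each $B_i$. Two distinct pieces are *adjacent* if they share a seam.

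A marked line runs through a sequence of pieces $(u_j)_{j\in\mathbb Z}$, one for each letter of its periodic word. Consecutive pieces are adjacent. By Lemma 7.2(2), the line enters and leaves each piece at different seams. So it traces a line in $T_P$. This line is the axis of every nontrivial element stabilizing the strip bounded by the marked line.

**Definition 9.1.** A *colouring* of a block $P$ is a map $\kappa$ from its pieces to $\{0,1,2\}$ such that

- adjacent pieces have different colours, and
- $\kappa(u_j)=\kappa(u_{j+2})$ along every marked line.

The block is *virtually colourable* if it has a colouring invariant under a finite index subgroup of its stabilizer in $H_n$.

**Lemma 9.2.** *A block of $\widetilde Z_n$ is virtually colourable if and only if it does not lie above $R^0$.*

*Proof.* For the straight system, give colour $i$ to the pieces above $B_i$. This is an invariant colouring.

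Suppose that a block with the twisted system has a colouring $\kappa$ invariant under a finite index subgroup. Identify one piece above $B_0$ with $\widetilde B$, with base vertex $\tilde o$ and stabilizer $\Gamma$. Then $\kappa$ is invariant under a finite index subgroup $\Gamma'\le\Gamma$. For $g\in\Gamma$ and $i=1,2$, let $\kappa_i(g)$ be the colour of the piece above $B_i$ that contains $g\tilde o$.

We have $\kappa_i(ga_1)=\kappa_i(g)$, because the two pieces are the same. The marked lines with label $a_j$ give $\kappa_i(ga_j)=\kappa_i(g)$ for $j\ge2$. So $\kappa_i$ is invariant under right multiplication by $K$. It is also invariant under left multiplication by $\Gamma'$. Since $\Gamma'K=\Gamma$, each $\kappa_i$ is constant.

The lifts of $t_1xt_2x^{-1}$ give $\kappa_1(1)=\kappa_2(x)$. Hence $\kappa_1(1)=\kappa_2(1)$. But these are the colours of two adjacent pieces, a contradiction. ∎

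### 9.2 Isomorphisms of finite index subgroups

**Lemma 9.3.** *Let $f\colon G\to G'$ be an isomorphism between finite index subgroups of $H_n$ and $H_{n'}$. There is an $f$-equivariant bijection from the blocks of $\widetilde Z_n$ to the blocks of $\widetilde Z_{n'}$ that preserves virtual colourability in both directions.*

*Proof.* We first show that for distinct pieces $u$ and $v$, the group $G_u\cap G_v$ is infinite cyclic if they are adjacent, and trivial otherwise. Let $g\ne1$ stabilize both.

Suppose $u$ and $v$ lie in different blocks. Then $g$ stabilizes a strip attached to the block $P$ containing $u$. So $g$ has an axis in $T_P$, although it fixes the vertex $u$. This is absurd. Hence $u$ and $v$ lie in the same block $P$, and $g$ fixes the path between them in $T_P$. By Lemma 7.2(1) this path contains only one seam. So $u$ and $v$ are adjacent and $g$ stabilizes their common seam. Conversely, a finite index subgroup of the stabilizer of a seam fixes the three pieces containing it. The same statements hold for $G'$.

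The group $f(G_u)$ is isomorphic to a finite index subgroup of $\Gamma$. Apply Lemma 7.2(3), first to the tree of blocks of $\widetilde Z_{n'}$, and then to the tree $T_{P'}$ of a fixed block $P'$. We find that $f(G_u)$ stabilizes a piece or a seam. It is not cyclic, so it stabilizes a piece $f_*u$, and this piece is unique.

The same argument applies to $f^{-1}$. By uniqueness, $f_*$ is an $f$-equivariant bijection between the sets of pieces, and $f(G_u)=G'_{f_*u}$. By the first two paragraphs it preserves adjacency.

Blocks correspond to the connected components of the adjacency relation. Seams correspond to triples of pairwise adjacent pieces. So $f_*$ induces an equivariant bijection of blocks, and equivariant isomorphisms $T_P\to T_{f_*P}$.

The lines of $T_P$ traced by marked lines are exactly the axes of the nontrivial elements of $G_P$ that stabilize a second block. Hence $f_*$ preserves these lines. It therefore transports colourings of $P$ to colourings of $f_*P$. Since $f(G_P)=G'_{f_*P}$, it preserves invariance under a finite index subgroup. ∎

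*Proof of Theorem 1.3 and Corollary 1.4.* By Proposition 8.4, all the groups $H_n$ are torsion-free uniform lattices of the complex $\widetilde Z_1$, and this complex has the stated geometric properties.

The complex $R$ is aspherical, and its Euler characteristic is
$$\chi(R)=3\chi(B)=3(7k+1)\ne0.$$
Let $G\le H_n$ have finite index $d$. Sum the Euler characteristics $\chi(G_P)$ over one block $P$ in each $G$-orbit. The total is $dn\,\chi(R)$. By Lemma 9.2, the part of this sum coming from blocks that are not virtually colourable is $d\,\chi(R)$.

By Lemma 9.3, both sums are preserved by any isomorphism from $G$ to a finite index subgroup of $H_{n'}$. Taking their ratio gives $n=n'$. So the groups $H_n$ are pairwise not abstractly commensurable.

By Agol's theorem [1], each $Z_n$ has a special finite cover. After a further finite cover it is also special in the sense used in [10], which refers to right-angled Coxeter groups; see [11, Sections 3 and 4]. These covers prove Corollary 1.4, and their fundamental groups prove Theorem 1.3. ∎

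## References

1. I. Agol, *The virtual Haken conjecture* (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. 18 (2013) 1045–1087.
2. H. Bass, R. Kulkarni, *Uniform tree lattices*, J. Amer. Math. Soc. 3 (1990) 843–902.
3. M. R. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer (1999).
4. K. S. Brown, *Cohomology of groups*, Springer (1982).
5. M. Burger, S. Mozes, *Lattices in product of trees*, Publ. Math. IHÉS 92 (2000) 151–194.
6. M. W. Davis, *The geometry and topology of Coxeter groups*, Princeton Univ. Press (2008).
7. N. S. Dergacheva, A. A. Klyachko, *Forester's lattices and small non-Leighton complexes*, arXiv:2407.06680.
8. B. Farb, G. C. Hruska, A. Thomas, *Problems on automorphism groups of nonpositively curved polyhedral complexes and their lattices*, arXiv:0803.2484.
9. M. Forester, *Incommensurable lattices in Baumslag–Solitar complexes*, arXiv:2207.14703.
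10. F. Haglund, *Commensurability and separability of quasiconvex subgroups*, Algebr. Geom. Topol. 6 (2006) 949–1024.
11. F. Haglund, D. T. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008) 1551–1620.
12. G. Higman, *A finitely generated infinite simple group*, J. London Math. Soc. 26 (1951) 61–64.
13. J. Huang, *Commensurability of groups quasi-isometric to RAAGs*, Invent. Math. 213 (2018) 1179–1247.
14. M. Kapovich, B. Kleiner, *Hyperbolic groups with low-dimensional boundary*, Ann. Sci. École Norm. Sup. 33 (2000) 647–669.
15. F. T. Leighton, *Finite common coverings of graphs*, J. Combin. Theory Ser. B 33 (1982) 231–238.
16. G. A. Niblo, L. D. Reeves, *Coxeter groups act on CAT(0) cube complexes*, J. Group Theory 6 (2003) 399–413.
17. E. Rips, *Subgroups of small cancellation groups*, Bull. London Math. Soc. 14 (1982) 45–47.
18. J.-P. Serre, *Trees*, Springer (1980).
19. J.-P. Serre, *Galois cohomology*, Springer (1997).
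20. S. Shepherd, *Commensurability of lattices in right-angled buildings*, arXiv:2203.01210.
21. L. Solomon, *A decomposition of the group algebra of a finite Coxeter group*, J. Algebra 9 (1968) 220–239.
22. D. T. Wise, *Non-positively curved squared complexes, aperiodic tilings, and non-residually finite groups*, PhD thesis, Princeton University (1996).
23. D. T. Wise, *Incoherent negatively curved groups*, Proc. Amer. Math. Soc. 126 (1998) 957–964.
24. D. J. Woodhouse, *Leighton's theorem and regular cube complexes*, Algebr. Geom. Topol. 23 (2023).
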